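\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}
\def\DD{{\mathbb D}}\def\TT{{\mathbb T}}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\C{{\mathcal C}}
\def\H{{\mathcal H}}\def\J{{\mathcal J}}\def\K{{\mathcal K}}
\def\L{{\mathcal L}}\def\M{{\mathcal M}}\def\N{{\mathcal N}}
\def\U{{\mathcal U}}\def\V{{\mathcal V}}
\def\gA{{\mathfrak A}}\def\gB{{\mathfrak B}}
\def\vir{{\rm Vir}}\def\SU{{\rm SU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Topological defects of conformal nets\\ and irrational rotations}
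\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the topological defects of a conformal net on $S^1$, that is, its solitonic sectors in which the stress-energy tensor is single valued. For the rank one lattice net $\mathrm U(1)_{2N}$ we determine all of them. They are the representations of a crossed product built on the rotation of the disc by the angle $2\pi\sqrt N$, so they are all of type I exactly when $N$ is a square. We deduce that the $E_8$ net, the Moonshine net, and all lattice and loop group nets of rank at least two have defects of type III, and that their irreducible defects cannot be classified by measurable real invariants.
\end{abstract}

\section{Introduction}

The symmetries of a quantum field theory are now commonly described through its topological defects. In two-dimensional conformal field theory, a defect is a line across which the fields may jump while the stress-energy tensor stays continuous. A line running in the time direction changes the Hilbert space attached to the circle. On the new space the Virasoro algebra acts as usual, but the other fields are multivalued. Internal automorphisms give the simplest examples, and Kramers--Wannier duality shows that there are more.

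One would like to know all the defects of a given model. Those that preserve a rational subtheory are well understood \cite{PZ,FFRS,Bis}, and for central charge $c<1$ there are no others. For $c\ge1$ one meets continuous families, and defects with continuous spectrum. The free boson has been studied at length in the physics literature \cite{FGRS,CL,TW,CLR}. As Choi, Lam and Rayhaun observe \cite{CLR}, there is no compact unitary theory with $c>1$ whose full category of defects is known.

A classification should list the irreducible defects and express every defect, in a unique way, as a direct integral of these. Since the work of Glimm \cite{Gli} one knows that such a description is tied to the type I property of the von Neumann algebras involved. For ordinary representations of conformal nets this property holds in the completely rational case \cite{KLM}, and for the $\mathrm U(1)$-current and Virasoro nets \cite{LT}. Certain twisted representations of the current net are classified in \cite{MS}. We call a net \emph{tame} if all its topological defects are of type I.

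We show here that the standard chiral models with $c>1$ are not tame, so that for them the classification problem has a negative answer. This applies to the $E_8$ and Moonshine nets, which are holomorphic and thus are complete two-dimensional theories on their own. It also applies to all lattice and loop group nets of rank at least two. In each case, no measurable function of the correlation functions can decide whether two irreducible defects are equivalent (Theorem \ref{th:main}).

The reason is found at $c=1$, where a complete description is possible. Let $\L_N$ be the net of the lattice $\sqrt{2N}\,\ZZ$ and let $\DD$ be the open unit disc. We prove that the defects of $\L_N$ are the representations of
\[
C_0(\RR\sqcup\DD)\rtimes\ZZ ,
\]
where $\ZZ$ translates $\RR$ by $\sqrt{2N}$ and rotates $\DD$ by $2\pi\sqrt N$ (Theorem \ref{th:lattice}). Thus $\L_N$ is tame if and only if $N$ is a square, although it is completely rational for every $N$. We also prove that tameness passes to all subnets and to extensions of finite index. Two commuting Ising subnets are then enough to destroy it.

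Some of the ingredients have a history. The action of $\SU(2)$ at the self-dual radius, and its irrational windings at other radii, underlie the exceptional boundary states of Friedan and Janik \cite{GR,Jan} and the continuous families of defects in \cite{FGRS,TW}. Noncommutative tori are familiar from branes in a magnetic background \cite{SW}. Our induction of defects is a form of the $\alpha$-induction of \cite{LR}. To our knowledge, the completeness of the list for $\L_N$ and the non-classification theorem are new.

Section 2 sets up defects, their disintegration and their behaviour under inclusions. Section 3 treats in turn the nets $\SU(2)_1$, $\mathrm U(1)$ and $\L_N$, then the general case and thermal states. Section 4 indicates some further directions.

\section{Preliminaries}

\subsection{Conformal nets and their defects}

A \textbf{conformal net} $\A$ is a local, diffeomorphism covariant net on $S^1$ with a unique vacuum $\Omega$, see \cite{KL04,CKLW}. Its vacuum space $\H_\A$ is separable and its local algebras are type III factors. It is additive, satisfies Haag duality $\A(I)'=\A(I')$, and has the split property \cite{MTW}. The implementers of the diffeomorphisms supported in $I$ generate $\vir(I)\subset\A(I)$.

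Let $\J$ be the set of non-empty open intervals of $\RR$ of length less than $2\pi$. For $I\in\J$ we write $\A(I)$ for the algebra of the arc $e^{iI}$, and $I'$ for the complementary arc.

A \textbf{(topological) defect} of $\A$ is a family $\pi=\{\pi_I\}_{I\in\J}$ of normal unital representations of the algebras $\A(I)$, on one separable Hilbert space $\H_\pi$, such that
\begin{enumerate}
\item $\pi_J|_{\A(I)}=\pi_I$ whenever $I\subset J$;
\item $\pi_{I+2\pi}(x)=\pi_I(x)$ for $x\in\vir(I)$.
\end{enumerate}
If condition 2 holds for all $x\in\A(I)$, we say that $\pi$ is \textbf{periodic}. The periodic defects are the usual locally normal representations of $\A$. It is enough to specify $\pi_I$ for $I$ of length at least $2$, because two intervals of length $2$ that overlap lie in a common member of $\J$.

We put $\M_\pi=\bigvee_I\pi_I(\A(I))$ and $\End(\pi)=\M_\pi'$. A defect is irreducible, factorial, or of a given type according to $\M_\pi$. The net is \textbf{tame} if every defect is of type I.

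Note that $\pi_I(\A(I))$ commutes with $\pi_K(\vir(K))$ whenever the arcs of $I$ and $K$ are disjoint. Indeed, by additivity we may assume that their closures are disjoint. By condition 2 we may then translate $K$ so that $I$ and $K$ lie in a common member of $\J$.

\subsection{Disintegration}

We follow \cite[Appendix C]{KLM} and \cite{LT} in passing to a separable $C^*$-algebra. For $I,J\in\J$ with end points in $2\pi\QQ$ and $\overline I\subset J$, fix a type I factor $\A(I)\subset\N(I,J)\subset\A(J)$, and let $\K(I,J)$ be its ideal of compact operators. Fix also countable, weakly dense, unital $*$-subrings $\V(I)=\V(I+2\pi)$ of $\vir(I)$. Let $\gA$ be the $C^*$-algebra generated by all $\pi_J(\K(I,J))$ and $\pi_I(\V(I))$, where $\pi$ is the direct sum of all defects on a fixed separable Hilbert space. It is separable and unital.

\begin{lemma}\label{lm:sep}
The defects of $\A$ correspond to the representations of $\gA$ on separable spaces that are non-degenerate on every $\K(I,J)$. The correspondence preserves the generated von Neumann algebra. A direct integral of representations of $\gA$ is a defect if and only if almost all its components are.
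\end{lemma}

\begin{proof}
A defect gives such a representation, and it generates $\M_\pi$ because $\K(I,J)''\supset\A(I)$.

Conversely, a representation $\sigma$ with the stated property extends from $\K(I,J)$ to a normal representation $\sigma_{I,J}$ of $\N(I,J)$. Let $y$ belong to $\K(I_1,J_1)$ with $J_1\subset I$, or to $\V(I)$. For $k\in\K(I,J)$ we have $yk\in\K(I,J)$, hence $\sigma_{I,J}(y)\sigma(k)=\sigma(y)\sigma(k)$, and so $\sigma_{I,J}(y)=\sigma(y)$. These elements $y$ generate $\A(I)$. The representations $\sigma_{I,J}|_{\A(I)}$ therefore agree on overlaps, and they are periodic on $\vir$.

Finally, non-degeneracy says that an increasing sequence of projections in $\K(I,J)$ tends strongly to $1$. In a direct integral this holds if and only if it holds almost everywhere.
\end{proof}

The reduction theory of \cite[\S\S7--8]{Dix} is thus available. Every defect is a direct integral of irreducible ones, and $\A$ is tame as soon as its factorial defects are of type I.

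\begin{lemma}\label{lm:field}
Let $\A$ be tame. Let $(X_s)_{s\in\Sigma}$ be a Borel family of irreducible defects on a Hilbert space $\H$, indexed by a standard Borel space and meeting each equivalence class exactly once. For a spectral measure $\xi$ on $\Sigma$, acting on a separable space $\H_\xi$, let $X_\xi=\int d\xi(s)\otimes X_s$ on $\H_\xi\otimes\H$. Then $\M_{X_\xi}=\xi''\otimes B(\H)$, and $\xi\mapsto X_\xi$ is an equivalence from spectral measures on $\Sigma$ to defects.
\end{lemma}

\begin{proof}
Consider $\int^\oplus X_s\,d\mu(s)$. Its diagonal algebra is maximal abelian in the commutant, so it contains the centre. Over almost every point of the spectrum of the centre we get a disintegration of a type I factor representation into irreducibles. Almost all of these are equivalent, so they correspond to a single $s$. Hence the diagonal algebra is the centre, which gives the formula for $\M_{X_\xi}$. Applied to $\xi\oplus\xi'$, the formula identifies the intertwiners.

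Now write any defect as $\int^\oplus\pi_t\,d\nu(t)$ with $\pi_t$ irreducible. We have $\pi_t\cong X_{s(t)}$ for a unique $s(t)$. The map $s$ has analytic graph, so it is measurable, and the equivalences can be chosen measurably. Thus the defect is equivalent to $X_\xi$, where $\xi$ is the image under $s$ of the diagonal spectral measure.
\end{proof}

A unit vector $\eta$ in an irreducible defect $\pi$ has \textbf{correlation functions}
\[
\omega(x_1,\dots,x_n)=\langle\eta,\pi_{I_1}(x_1)\cdots\pi_{I_n}(x_n)\eta\rangle .
\]
We give the set of all such $\omega$ the $\sigma$-algebra generated by these evaluations. We say that the irreducible defects are \textbf{classifiable} if there is a measurable real function $f$ such that $f(\omega)=f(\omega')$ exactly when the underlying defects are equivalent. Allowing countably many real functions would make no difference. The next result is the classical argument of Glimm and Effros \cite{Gli,Eff}; we check that it is compatible with local normality.

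\begin{proposition}\label{pr:glimm}
If $\A$ is not tame, its irreducible defects are not classifiable.
\end{proposition}

\begin{proof}
Let $\rho$ be a factorial defect not of type I. Then $\gB=\rho(\gA)$ is separable and prime, and its pure state space $P$ is Polish. Let $P_0\subset P$ consist of the states whose GNS representation is faithful on $\gB$ and is a defect.

Faithfulness is a dense $G_\delta$ condition, since $\gB$ is separable and prime. Being a defect means that $\sup_n\omega(b^*e_nb)=\omega(b^*b)$ for countably many $b\in\gB$ and for an increasing approximate unit $(e_n)$ of each $\K(I,J)$. This is again a $G_\delta$ condition. It is dense by \cite[3.4.1]{Dix}, because the irreducible defects in a disintegration of $\rho$ separate the points of $\gB$. So $P_0$ is comeagre, and each of its points has a dense orbit under the unitary group of $\gB$.

By Kaplansky's theorem, each evaluation of a correlation function is a pointwise limit on $P_0$ of a sequence of continuous functions. A classifying function would thus be Borel and invariant on $P_0$, hence constant on a comeagre set \cite[8.46]{Kec}. It remains to see that the class of any $\omega\in P_0$ is meagre.

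The algebra $\pi_\omega(\gB)$ contains no non-zero compact operator, for otherwise $\rho$ would be of type I. Let $(\zeta_j)$ be dense in the unit sphere of the GNS space. The class of $\omega$ is the union of the sets
\[
O_j=\{\omega_\eta:\ \|\eta\|=1,\ |\langle\eta,\zeta_j\rangle|\ge\tfrac12\}.
\]
Suppose that $\omega_{\eta_n}\in O_j$ tends to a pure state $\omega'$, and that $\eta_n\to\eta$ weakly. Then $\eta\ne0$ and $\omega'\ge\omega_\eta$, so $\omega'=\omega_{\eta/\|\eta\|}\in O_j$. Thus $O_j$ is closed in $P$. By Glimm's lemma \cite[11.2.1]{Dix}, every state is a limit of states $\omega_{\eta_n}$ with $\eta_n\to0$ weakly. Hence $O_j$ has empty interior.
\end{proof}

\subsection{Subnets}

Let $\B\subset\A$ be a M\"obius covariant subnet, and let $e$ be the projection onto its vacuum space $\H_\B\subset\H_\A$. There are normal conditional expectations $E:\A(I)\to\B(I)$, compatible with inclusions and determined by $E(x)e=exe$ \cite{LR}. We call the subnet \textbf{conformal} if it contains $\vir$. An arbitrary subnet $\B$ is a conformal net on $\H_\B$, and with its coset $\B^c$ it generates a conformal subnet isomorphic to $\B\otimes\B^c$. This is \cite[Sections 5.4 and 7]{CKLW}, which applies to every conformal net by \cite{HT}.

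We shall use Tomiyama's theorem \cite{Tom}: the range of a normal conditional expectation on a von Neumann algebra of type I is of type I, and the same holds with ``semifinite'' in place of ``type I''.

\begin{lemma}\label{lm:ind}
Let $\B\subset\A$ be a conformal subnet and $\pi$ a defect of $\B$. There is a defect $\hat\pi$ of $\A$ whose restriction to $\B$ contains $\pi$, and such that $\End(\pi)$ is the range of a normal conditional expectation on $\End(\hat\pi)$.
\end{lemma}

\begin{proof}
Since $\B(I)$ is a type III factor, there are unitaries $V_I:\H_\pi\to\H_\B$ with $V_I\pi_I(b)V_I^*=b$ for $b\in\B(I)$. If $I\cap J\neq\emptyset$, then $u_{IJ}=V_IV_J^*$ belongs to $\B((I\cap J)')$ by Haag duality. We may therefore let it act on $\H_\A$. If $I\cap J\cap K\ne\emptyset$, the identity $u_{IJ}u_{JK}=u_{IK}$ takes place in one local algebra, so it also holds on $\H_\A$.

Put $I_n=(n-1,n+1)$ and choose unitaries $\hat V_n$ on $\H_\A$ with $\hat V_n\hat V_{n+1}^*=u_{I_nI_{n+1}}$. For $I$ meeting $I_n$ set $\hat V_I=u_{II_n}\hat V_n$. An interval that meets $I_n$ and $I_{n+1}$ meets their intersection, so this does not depend on $n$, and $\hat V_I\hat V_J^*=u_{IJ}$. Define
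\[
\hat\pi_I(x)=\hat V_I^*x\hat V_I,\qquad x\in\A(I).
\]
Condition 1 holds because $u_{IJ}$ commutes with $\A(I\cap J)$.

To check condition 2, let $x\in\vir(K_0)$. Choose $K\in\J$ containing $\overline{K_0}$, and $J=(s,s+2\pi-\varepsilon)$ with $[s-\varepsilon,s]\subset K_0$. The interval $P$ between $K_0$ and $K_0+2\pi$ lies in $J$. The operator $y=V_J\pi_{K_0}(x)V_J^*$ commutes with $\B(P)$, so $y\in\B(K_0)$. Let $L$ be either $K$ or $K+2\pi$. As $\pi$ is periodic on $\vir$, we have in both cases
\[
y=u_{JL}\,x\,u_{JL}^* .
\]
Now $J\cap L$ contains an interval $Q$ whose arc is disjoint from that of $K_0$. The last identity takes place in $\B(Q')$, hence holds on $\H_\A$. It says that $\hat\pi_L(x)=\hat V_J^*y\hat V_J$ for both choices of $L$. Thus $\hat\pi$ is a defect.

The projection $e$ commutes with the $u_{IJ}$. So the coisometry $V_I^*e\hat V_I$ does not depend on $I$, and it intertwines $\hat\pi|_\B$ with $\pi$.

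Finally, $T\mapsto(\hat V_IT\hat V_I^*)_I$ identifies $\End(\hat\pi)$ with the algebra of families
\[
T_I\in\A(I'),\qquad T_I=u_{IJ}T_Ju_{IJ}^*\quad\text{for } I\cap J\ne\emptyset .
\]
In the same way $\End(\pi)$ is the subalgebra of families with $T_I\in\B(I')$. Since $u_{IJ}\in\B((I\cap J)')$, the map $(T_I)\mapsto(E(T_I))$ is the required expectation.
\end{proof}

\begin{lemma}\label{lm:res}
Let $\B\subset\A$ be a conformal subnet of finite index $\mu$, and $\pi$ a defect of $\A$. Then $\End(\pi)$ is the range of a normal conditional expectation on $\End(\pi|_\B)$.
\end{lemma}

\begin{proof}
Take a finite Pimsner--Popa basis $b_i\in\A(I)$, so that $\sum b_ieb_i^*=1$ and $\sum b_ib_i^*=\mu$ \cite{PP,LR}. The first identity gives $x=\sum b_iE(b_i^*x)$ for $x\in\A(J)$ and every $J\supset I$. For $T\in\End(\pi|_\B)$ put
\[
\Phi(T)=\mu^{-1}\sum_i\pi_I(b_i)\,T\,\pi_I(b_i)^* .
\]
Let $(c_j)$ be any basis in $\A(J)$ and $x\in\A(J)$. Omitting $\pi_J$, we have
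\[
x\sum_jc_jTc_j^*=\sum_{i,j}b_i\,T\,E(b_i^*xc_j)c_j^*=\sum_ib_iTb_i^*\,x .
\]
With $x=1$ this shows that $\Phi(T)$ depends neither on the basis nor on $I$. With general $x$ it shows that $\Phi(T)\in\End(\pi)$. The map $\Phi$ is normal, positive, and the identity on $\End(\pi)$.
\end{proof}

\begin{proposition}\label{pr:perm}
Let $\B\subset\A$ be a subnet. If $\B$ has a defect that is not of type I, so has $\A$. The converse holds if $\B$ is conformal and of finite index. Both statements remain true with ``semifinite'' in place of ``of type I''.
\end{proposition}

\begin{proof}
The tensor product of a defect $\pi$ of $\B$ with the vacuum representation of $\B^c$ is a defect of $\B\otimes\B^c$, with commutant $\End(\pi)\otimes1$. Now apply Lemmas \ref{lm:ind} and \ref{lm:res} and Tomiyama's theorem.
\end{proof}

\section{Classification of defects}

\subsection{The net $\SU(2)_1$}

Let $U$ be the projective vacuum representation of the loop group of $\SU(2)$ at level one, and $\C$ the net it generates \cite{PS,Xu00}. We need the following known facts.

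The constant loops act on $\C$ through $G=\mathrm{SO}(3)$, with fixed point net $\vir$ \cite{Reh}. For each finite-dimensional unitary representation $D$ of $G$, the algebra $\C(I)$ contains a \textbf{multiplet}: isometries $\psi_j$ with $\sum\psi_j\psi_j^*=1$ and $g(\psi_j)=\sum_i\psi_iD_{ij}(g)$. Together with $\vir(I)$, the multiplets generate $\C(I)$ \cite{DR,Car}. Finally, $\C$ is completely rational with two irreducible representations, so every representation is a direct sum of these \cite{Xu00,KLM}.

A \textbf{path with monodromy} $k\in\SU(2)$ is a smooth map $\gamma:\RR\to\SU(2)$ with $\gamma(x+2\pi)=\gamma(x)k$. Let $\gamma_I$ be any loop that agrees with $\gamma$ on $I$, and put
\[
\sigma^\gamma_I=\Ad U(\gamma_I)|_{\C(I)} .
\]
These are compatible automorphisms of the local algebras. For a loop $\eta$ and $s\in\SU(2)$ we have
\begin{equation}\label{eq:sigma}
\sigma^\gamma_{I+2\pi}=\sigma^\gamma_I\circ\Ad U(k),\qquad
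\sigma^{\eta\gamma}=\Ad U(\eta)\circ\sigma^\gamma,\qquad
\sigma^{\gamma s}=\sigma^\gamma\circ\Ad U(s).
\end{equation}
So $\sigma^\gamma$ is an irreducible defect, and its class depends only on $k$. The two irreducible representations of $\C$ are obtained for $k=\pm1$.

\begin{proposition}\label{pr:su2}
Every factorial defect of $\C$ is a multiple of some $\sigma^\gamma$. In particular, $\C$ and all its subnets are tame.
\end{proposition}

\begin{proof}
Let $\pi$ be factorial. For a multiplet of type $D$ in $\C(I)$, set
\[
Z^D_{ij}=\pi_I(\psi_i)^*\,\pi_{I+2\pi}(\psi_j).
\]
Two multiplets of type $D$ in $\C(J)$ are related by $\psi'_j=u\psi_j$, where $u=\sum\psi'_j\psi_j^*$ is a $G$-invariant unitary. So $u\in\vir(J)$ and $\pi_J(u)=\pi_{J+2\pi}(u)$. It follows that $Z^D$ depends neither on the multiplet nor on $I$.

Given $K=(t,t+1)$, take $I=(t-3,t-2)$. Each of $I$ and $I+2\pi$ is disjoint from $K$ and lies with $K$ in a member of $\J$. Hence $Z^D_{ij}$ commutes with $\pi_K(\C(K))$. By additivity it is central, so it is a scalar.

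Thus $\pi_{I+2\pi}(\psi_j)=\sum_i\pi_I(\psi_i)Z^D_{ij}$, with $Z^D$ a unitary matrix. Products of multiplets are multiplets, so $Z^{D\otimes D'}=Z^D\otimes Z^{D'}$. If $r$ intertwines $D$ with $D'$, then $\sum\psi'_ir_{ij}\psi_j^*\in\vir(I)$, which gives $rZ^D=Z^{D'}r$. By Tannaka duality there is $k\in\SU(2)$ with $Z^D=D(k)$ for all $D$. Therefore $\pi_{I+2\pi}=\pi_I\circ\Ad U(k)$.

Let $\gamma$ have monodromy $k$. By \eqref{eq:sigma}, the family $\pi_I\circ(\sigma^\gamma_I)^{-1}$ is periodic, and it generates the same factor as $\pi$. So it is a multiple of some $\sigma^{\gamma'}$ with monodromy $\pm1$, and $\pi$ is a multiple of $\sigma^{\gamma'\gamma}$. The last assertion follows from Proposition \ref{pr:perm}.
\end{proof}

\subsection{The $\mathrm U(1)$-current net}

Write $d(w)=\mathrm{diag}(w,\bar w)$ and $T=d(\TT)\subset\SU(2)$. The fixed point net $\U=\C^T$ is the $\mathrm U(1)$-current net \cite{BMT}. Up to a phase, its Weyl operators are $W(f)=U(d(e^{if/\sqrt2}))$, with $f$ real and periodic.

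Let $f$ be smooth with $f(x+2\pi)=f(x)+2\pi q$, and let $f_I$ be a periodic function equal to $f$ on $I$. Then $\Ad W(f_I)$ defines an irreducible representation of $\U$ on $\H_\U$. Its class depends only on the charge $q$ and determines it, and its lowest weight is $q^2/2$. We denote by $X_q$ the representation given by $f(x)=qx$. The Frenkel--Kac--Segal decomposition of $\H_\C$ into weight spaces for $T$ \cite{PS} gives
\begin{equation}\label{eq:fks}
\sigma^\gamma|_\U\cong\bigoplus_{m\in\ZZ}X_{\sqrt2\,(m+\varphi)}\qquad\text{for }\gamma(x)=d(e^{i\varphi x}).
\end{equation}

For $a\in\DD$ put
\[
k(a)=\begin{pmatrix}a&-\sqrt{1-|a|^2}\\ \sqrt{1-|a|^2}&\bar a\end{pmatrix},\qquad \operatorname{Re}a=\cos2\pi\varphi(a),\quad 0<\varphi(a)<\tfrac12 .
\]
Let $\gamma_a(x)=k(a)^{x/2\pi}$, with the principal logarithm, and let $X_a=\sigma^{\gamma_a}|_\U$. Every $k\notin T$ is conjugate under $T$ to $k(k_{11})$, and $T$ fixes $\U$. So \eqref{eq:sigma} gives
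\begin{equation}\label{eq:normal}
\sigma^\gamma|_\U\cong X_{k_{11}}\qquad\text{if $\gamma$ has monodromy }k\notin T .
\end{equation}
We now have a Borel family $X_s$ indexed by the disjoint union $\Sigma=\RR\sqcup\DD$. We identify all its Hilbert spaces with one space $\H$.

\begin{lemma}\label{lm:irr}
For $a\in\DD$ the defect $X_a$ is irreducible and not periodic. Its restriction to $\vir$ is the direct sum of the irreducible representations with lowest weights $(m+\varphi(a))^2$, $m\in\ZZ$.
\end{lemma}

\begin{proof}
The path $\gamma_a$ takes values in a maximal torus $T'\ne T$. Let $P_m$ be the projections onto the weight spaces of $T'$ in $\H_\C$. Conjugating \eqref{eq:fks}, we see that $\vir$ acts on $P_m\H_\C$ as on the Fock space with lowest weight $(m+\varphi(a))^2$. Since $2\varphi(a)\notin\ZZ$, these Virasoro representations are irreducible \cite{KR} and pairwise inequivalent. Hence every element of $\End(X_a)$ has the form $\sum c_mP_m$.

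The closure of $\U(I)\Omega$ contains the weight one vector of the current of $T$. As $T'\neq T$, this vector has a non-zero component in $P_1\H_\C$. So some $x\in\U(I)$ has a non-zero Fourier component $x_1\in\C(I)$ of degree one for $T'/\{\pm1\}$. The factor $\C(I)^{T'}$ acts faithfully on each $P_m\H_\C$ and contains $x_1^*x_1$. Therefore $P_{m+1}xP_m=x_1P_m\ne0$ for every $m$.

We may take $(\gamma_a)_I$ to be a contractible loop in $T'$, and then $U((\gamma_a)_I)$ commutes with the $P_m$. So $P_{m+1}X_{a,I}(x)P_m\ne0$, which forces $c_m=c_{m+1}$.

Since $k(a)\notin T$ moves the current of $T$, the defect is not periodic by \eqref{eq:sigma}.
\end{proof}

Next we describe what happens when a charge $q\in\RR$ is added to a defect. For $n\in\ZZ$ choose a smooth function $f_n$ on $\RR$ that vanishes on $(-\infty,n+\frac13]$ and equals $2\pi q$ on $[n+\frac23,\infty)$. For $J\supset(n,n+1)$, let $\beta_n$ be the automorphism $\Ad W((f_n)_J)$ of $\U(J)$. The unitary $w_n=W(f_n-f_{n+1})$ belongs to $\U((n,n+2))$, and $\beta_n=\Ad w_n\circ\beta_{n+1}$.

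Given a defect $\pi$ of $\U$, define unitaries $u_n$ by $u_0=1$ and $u_{n+1}=u_n\,\pi_{(n,n+2)}(w_n)$, and put
\[
\pi^q_J=\Ad u_n\circ\pi_J\circ\beta_n,\qquad J\supset(n,n+1).
\]
This does not depend on the choice of $n$. The operation $\pi\mapsto\pi^q$ respects intertwiners and direct integrals. Let $\theta_q$ be the homeomorphism of $\Sigma$ given by
\[
\theta_q(p)=p+q\quad(p\in\RR),\qquad\theta_q(a)=e^{\sqrt2\pi iq}\,a\quad(a\in\DD).
\]

\begin{lemma}\label{lm:shift}
$X_s^q\cong X_{\theta_q(s)}$ for all $s\in\Sigma$.
\end{lemma}

\begin{proof}
Let $\gamma$ have monodromy $k$, and put $\pi=\sigma^\gamma|_\U$, $\lambda=e^{\sqrt2\pi iq}$ and $\tau_n=d(e^{if_n/\sqrt2})$. Then $\tau_n=1$ to the left of $(n,n+1)$ and $\tau_n=d(\lambda)$ to its right. So there is a unique path $\gamma_n$ with monodromy $k\,d(\lambda)$ that equals $\gamma\tau_n$ on $(n+1-2\pi,\,n+2\pi)$. For $J\supset(n,n+1)$ we have $\sigma^{\gamma_n}_J=\pi_J\circ\beta_n$ on $\U(J)$.

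The loop $\gamma_n\gamma_{n+1}^{-1}$ is supported in $(n,n+2)$, where it equals $\gamma\,\tau_n\tau_{n+1}^{-1}\gamma^{-1}$. Hence $U(\gamma_n\gamma_{n+1}^{-1})$ is $\pi_{(n,n+2)}(w_n)$ up to a phase. By \eqref{eq:sigma} we get $\sigma^{\gamma_0}=\Ad u_n\circ\sigma^{\gamma_n}$ for all $n$. This means that $\pi^q=\sigma^{\gamma_0}|_\U$.

The upper left entry of $k(a)d(\lambda)$ is $\lambda a$, so \eqref{eq:normal} gives the claim on $\DD$. On $\RR$ the same computation applies, with real functions and Weyl operators in place of paths and $U$.
\end{proof}

\begin{theorem}\label{th:u1}
The defects $X_s$, $s\in\Sigma$, are pairwise inequivalent, and every irreducible defect of $\U$ is equivalent to one of them. The map $\xi\mapsto X_\xi$ is an equivalence from spectral measures on $\Sigma$ to defects of $\U$.
\end{theorem}

\begin{proof}
The $X_q$ with $q\in\RR$ are pairwise inequivalent and periodic, while the $X_a$ are not periodic. If $X_a\cong X_b$, then $\operatorname{Re}a=\operatorname{Re}b$ by Lemma \ref{lm:irr}. By Lemma \ref{lm:shift} we also have $X_{\lambda a}\cong X_{\lambda b}$ for every $\lambda\in\TT$. Hence $a=b$.

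Let $\pi$ be an irreducible defect of $\U$. By Lemma \ref{lm:ind} it is contained in the restriction of a defect of $\C$. By Proposition \ref{pr:su2}, the latter is a direct integral of multiples of defects $\sigma^\gamma$. A vector state of $\pi$ is thus an integral of vector functionals of such multiples. It is pure on the separable algebra of $\U$, so almost all of these functionals are proportional to it. Therefore $\pi\subset\sigma^\gamma|_\U$ for some $\gamma$, and $\pi\cong X_s$ for some $s$ by \eqref{eq:fks} and \eqref{eq:normal}.

Since $\U$ is tame by Proposition \ref{pr:su2}, Lemma \ref{lm:field} gives the last statement.
\end{proof}

\subsection{Rank one lattice nets}

Let $N\ge1$ and $\alpha=\sqrt{2N}$, and take $q=\alpha$ in the definitions above. The net $\L_N$ is the local extension of $\U$ by the charge $\alpha$ \cite{BMT}. It has the same Virasoro subnet as $\U$. There are unitaries $v_n\in\L_N((n,n+1))$ with $v_nv_{n+1}^*=w_n$ and the following properties, for $J\supset(n,n+1)$. The algebra $\L_N(J)$ is generated by $\U(J)$ and $v_n$; one has $\Ad v_n=\beta_n$ on $\U(J)$; and $E(v_n^j)=0$ for $j\ne0$.

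\begin{lemma}\label{lm:ext}
The extensions to $\L_N$ of a defect $\pi$ of $\U$ correspond bijectively to the unitaries $v$ on $\H_\pi$ with $\Ad v\circ\pi=\pi^\alpha$. The unitary $v$ is the image of $v_0$.
\end{lemma}

\begin{proof}
In an extension, the image of $v_n$ must be $u_n^*v$, and $\Ad v_n=\beta_n$ becomes $\Ad v\circ\pi=\pi^\alpha$. In particular $v$ determines the extension.

Conversely, given $v$, put $\tilde v_n=u_n^*v$. Then $\Ad\tilde v_n\circ\pi_J=\pi_J\circ\beta_n$ for $J\supset(n,n+1)$. We must show that $xv_n^j\mapsto\pi_J(x)\tilde v_n^j$ extends to a normal representation of $\L_N(J)$.

Choose $\tilde J\in\J$ containing $\overline J$, and a real function $g$ supported in $\tilde J$ with $g=1$ on $J$. By the Weyl relations, $W(tg)$ commutes with $\U(J)$ and $\beta_n(W(tg))=e^{\pm it\alpha}W(tg)$. So $\Ad\pi_{\tilde J}(W(tg))$ fixes $\pi_J(\U(J))$ and multiplies $\tilde v_n$ by $e^{\mp it\alpha}$. This is a continuous circle action on $\pi_J(\U(J))\vee\{\tilde v_n\}''$. Its average is a faithful normal expectation onto $\pi_J(\U(J))$ that annihilates $\tilde v_n^j$ for $j\ne0$.

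Composing with the vacuum state of $\U(J)$, we obtain a faithful normal state. Its value on $\pi_J(x)\tilde v_n^j$ is the vacuum expectation value of $xv_n^j$. The GNS construction now gives a normal isomorphism with $\L_N(J)$.

This isomorphism does not depend on $n$, since $\tilde v_n=\pi_{(n,n+2)}(w_n)\tilde v_{n+1}$. So condition 1 holds. Condition 2 only involves $\vir\subset\U$.
\end{proof}

\begin{theorem}\label{th:lattice}
The category of defects of $\L_N$ is equivalent to the category of non-degenerate representations, on separable spaces, of
\[
\gB_N=C_0(\RR\sqcup\DD)\rtimes_\theta\ZZ,\qquad \theta(p)=p+\sqrt{2N},\quad\theta(a)=e^{2\pi i\sqrt N}a .
\]
The defect attached to a representation $\rho$ generates $\rho(\gB_N)''\otimes B(\H)$.
\end{theorem}

\begin{proof}
Note that $\theta=\theta_\alpha$. By Lemma \ref{lm:shift} there are unitaries $Y_s$ with $X_s^\alpha=\Ad Y_s\circ X_{\theta(s)}$. They are unique up to a phase, so they can be chosen to be Borel in $s$. For a spectral measure $\xi$ we get
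\[
X_\xi^\alpha=\Ad Y_\xi\circ X_{\theta_*\xi},\qquad Y_\xi=\int d\xi(s)\otimes Y_s\in\xi''\otimes B(\H).
\]
By Theorem \ref{th:u1} and Lemma \ref{lm:ext}, a defect of $\L_N$ is given by a spectral measure $\xi$ and a unitary $v$ with $\Ad v\circ X_\xi=X^\alpha_\xi$. This equation says that $Y_\xi^*v$ intertwines $X_\xi$ with $X_{\theta_*\xi}$. By Theorem \ref{th:u1} again, it is equivalent to
\[
v=Y_\xi\,(S\otimes1),\qquad S\,\xi\,S^*=\theta_*\xi ,
\]
for a unitary $S$ on $\H_\xi$. Such pairs $(\xi,S)$ are the covariant representations defining $\gB_N$.

The algebra of the defect is generated by $\xi''\otimes B(\H)$ and $v$. It is therefore $(\xi''\vee\{S\}'')\otimes B(\H)$. Applying this to direct sums identifies the intertwiners.
\end{proof}

\begin{corollary}\label{co:square}
The net $\L_N$ is tame if and only if $N$ is a square. Otherwise it has factorial defects of type $\mathrm{II}_\infty$ and of type $\mathrm{III}$.
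\end{corollary}

\begin{proof}
The algebra $C_0(\RR)\rtimes\ZZ$ is of type I. If $N$ is a square, then $\theta$ is trivial on $\DD$ and $C_0(\DD)\rtimes\ZZ$ is commutative. If not, $\sqrt N$ is irrational. Each circle $|a|=r$ with $0<r<1$ then gives a quotient of $\gB_N$ that is an irrational rotation algebra. Its trace generates a factor of type $\mathrm{II}_1$, and it has type III factor representations by \cite{Gli}.
\end{proof}

\begin{remark}\label{rm:two}
For $N$ not a square, the failure of unique decomposition is explicit. Disintegrate the trace representation on $|a|=r$ with respect to each of the two maximal abelian algebras generated by the right actions of $\xi$ and of $S$. In the first case every irreducible component has $\xi$ atomic. In the second, $\xi$ is equivalent to Lebesgue measure in every component. So one defect is a direct integral over two families of irreducible defects with no member in common.
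\end{remark}

\subsection{General case}

\begin{theorem}\label{th:main}
Let $N$ be a positive integer that is not a square. Suppose that a conformal net $\A$ has a subnet isomorphic to $\L_N$, or to a conformal subnet of $\L_N$ of finite index. Then $\A$ has a factorial defect of type $\mathrm{III}$, and its irreducible defects are not classifiable.
\end{theorem}

\begin{proof}
By Corollary \ref{co:square}, $\L_N$ has a defect that is not semifinite. By Proposition \ref{pr:perm}, so does each of its conformal subnets of finite index, and then so does $\A$. The central decomposition of this defect has type III components, which are defects by Lemma \ref{lm:sep}. Proposition \ref{pr:glimm} gives the last claim.
\end{proof}

In the following examples, the inclusions of unitary vertex operator algebras give inclusions of nets by \cite{CKLW}.

\begin{example}[Lattice nets]\label{ex:lattice}
Let $L$ be an even positive lattice of rank at least two. A vector of squared length $2N$ gives a subnet $\L_N$ of the lattice net. Take two non-zero orthogonal vectors $x,y\in L$. If their squared lengths are $2r^2$ and $2s^2$ with $r,s\in\ZZ$, then $sx+ry$ has $N=2r^2s^2$, which is not a square. So one of $x$, $y$, $sx+ry$ always satisfies the hypothesis of Theorem \ref{th:main}. This covers the $E_8$ net and the nets of the Niemeier lattices.
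\end{example}

\begin{example}[Loop group nets]
The net of a simple, simply connected compact Lie group at level $k$ contains the net of the coroot lattice, with the basic inner product multiplied by $k$. By Example \ref{ex:lattice}, the theorem applies at every level when the rank is at least two. It also applies to $\SU(2)_k\supset\L_k$ when $k$ is not a square.
\end{example}

\begin{example}[The Moonshine net]
The tensor product of two Ising nets is the $\ZZ_2$-orbifold of $\L_2$ \cite{DGH}. So the theorem applies to every net with two commuting Ising subnets. The Moonshine net has $48$ of them \cite{KL06}.
\end{example}

For the known nets with $c\le1$ we obtain a complete answer.

\begin{corollary}
Every conformal net with $c<1$ is tame. Among the nets $\L_N$, their $\ZZ_2$-orbifolds and the subnets of $\SU(2)_1$, the tame ones are exactly those isomorphic to a subnet of $\SU(2)_1$.
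\end{corollary}

\begin{proof}
For $c<1$ the Virasoro subnet is completely rational and has finite index \cite{KL04}. Its defects are its representations, so it is tame and Proposition \ref{pr:perm} applies. For the second claim, note that $\L_{m^2}=\C^{\ZZ_m}$, and use Proposition \ref{pr:su2} and Theorem \ref{th:main}.
\end{proof}

\subsection{Thermal states and open problems}

A defect restricts to a representation of $\vir$ on the circle. It therefore has a canonical conformal Hamiltonian $L_0$, and $e^{itL_0}$ is a finite product of local operators of $\vir$ \cite{DFK}. For given $I$ and small $t$, write the rotation by $t$ as $g_1g_2$, where $g_1$ is supported in a slightly larger interval and $g_2$ in $I'$. The implementer of $g_2$ commutes with $\pi_I(\A(I))$. Hence $\Ad e^{itL_0}$ implements the rotations of $\A$, lifted to $\RR$.

\begin{proposition}
Let $N$ be a non-square and $0<r<1$. Let $\pi$ be the defect of $\L_N$ given by the trace representation on $|a|=r$, and let $\tau$ be the trace of the factor $\M_\pi$. For every $\beta>0$,
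\[
\omega_\beta(x)=\frac{\tau(e^{-\beta L_0}x)}{\tau(e^{-\beta L_0})}
\]
is an extremal rotational KMS state of type $\mathrm{II}_\infty$. It is not a mixture of Gibbs states of irreducible defects.
\end{proposition}

\begin{proof}
On $X_\xi$ the operator $L_0$ is the direct integral of the Hamiltonians of the $X_a$. Normalize $\tau$ as the tensor product of the tracial state with $\Tr$. By Lemma \ref{lm:irr},
\[
\tau(e^{-\beta L_0})=\prod_{n\ge1}(1-e^{-\beta n})^{-1}\int_0^{2\pi}\sum_{m\in\ZZ}e^{-\beta(m+\varphi(re^{it}))^2}\,\frac{dt}{2\pi}<\infty .
\]
So $\omega_\beta$ is a faithful normal state of $\M_\pi$, and the trace property gives the KMS condition. It is factorial, hence extremal. Gibbs states of irreducible defects are KMS states of type I, so it cannot be a mixture of them.
\end{proof}

Longo and Tanimoto show that a factorial rotational KMS state of type II in an ordinary representation would have this form \cite{LT}. Our examples are not periodic, and they do not decide whether such representations exist.

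Theorem \ref{th:main} does not cover every net with $c>1$. The Virasoro nets are tame for all $c$ by \cite{LT}, since their defects are representations. We do not know whether any other net with $c>1$ is tame.

Note also that the obstruction concerns the Hilbert spaces of the defects. It leaves room for a coarser classification, for instance by primitive ideals or by the action on local operators. For $\L_N$, all the irreducible defects over one circle $|a|=r$ have the same kernel in $\gB_N$, and that circle carries a single trace.

\section{Outlook}

By Lemma \ref{lm:irr}, the type $\mathrm{II}_\infty$ defect on $|a|=r$ has its Virasoro lowest weights spread over the bands $(m+\varphi)^2$ with $|\cos2\pi\varphi|\le r$. Such bands are characteristic of the Friedan--Janik boundary states \cite{GR,Jan}. This suggests that those states, and the defects with continuous spectrum of the non-chiral boson, are factorial objects of type II. Testing this would require a version of Theorem \ref{th:lattice} for nets on the two-dimensional cylinder.

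It would also be interesting to compute the fusion of the defects of $\L_N$ in terms of $\gB_N$. The irreducible defects have no usable parametrization, but the traces do, and a fusion rule may be best expressed as a convolution of traces.

{\small
\begin{thebibliography}{99}
\bibitem{Bis} M. Bischoff, Generalized orbifold construction for conformal nets, \emph{Rev. Math. Phys.} 29 (2017).
\bibitem{BMT} D. Buchholz, G. Mack, I. Todorov, The current algebra on the circle as a germ of local field theories, \emph{Nucl. Phys. B Proc. Suppl.} 5B (1988).
\bibitem{Car} S. Carpi, Classification of subsystems for the Haag--Kastler nets generated by $c=1$ chiral current algebras, \emph{Lett. Math. Phys.} 47 (1999).
\bibitem{CKLW} S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} 254 (2018).
\bibitem{CL} C.-M. Chang, Y.-H. Lin, Lorentzian dynamics and factorization beyond rationality, \emph{JHEP} (2021).
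\bibitem{CLR} Y. Choi, H. T. Lam, B. C. Rayhaun, All symmetries and boundaries of the two-dimensional free scalar from continuous flat-gauging, arXiv:2610.40818.
\bibitem{DFK} C. D'Antoni, K. Fredenhagen, S. K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, \emph{Lett. Math. Phys.} 67 (2004).
\bibitem{Dix} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.
\bibitem{DGH} C. Dong, R. Griess, G. H\"ohn, Framed vertex operator algebras, codes and the Moonshine module, \emph{Commun. Math. Phys.} 193 (1998).
\bibitem{DR} S. Doplicher, J. E. Roberts, Fields, statistics and non-abelian gauge groups, \emph{Commun. Math. Phys.} 28 (1972).
\bibitem{Eff} E. G. Effros, Transformation groups and $C^*$-algebras, \emph{Ann. of Math.} 81 (1965).
\bibitem{FFRS} J. Fr\"ohlich, J. Fuchs, I. Runkel, C. Schweigert, Duality and defects in rational conformal field theory, \emph{Nucl. Phys. B} 763 (2007).
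\bibitem{FGRS} J. Fuchs, M. R. Gaberdiel, I. Runkel, C. Schweigert, Topological defects for the free boson CFT, \emph{J. Phys. A} 40 (2007).
\bibitem{GR} M. R. Gaberdiel, A. Recknagel, Conformal boundary states for free bosons and fermions, \emph{JHEP} (2001).
\bibitem{Gli} J. Glimm, Type I $C^*$-algebras, \emph{Ann. of Math.} 73 (1961).
\bibitem{HT} A. G. Henriques, J. E. Tener, Integrable VOAs, arXiv:2612.14770.
\bibitem{Jan} R. A. Janik, Exceptional boundary states at $c=1$, \emph{Nucl. Phys. B} 618 (2001).
\bibitem{KR} V. G. Kac, A. K. Raina, \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.
\bibitem{KL04} Y. Kawahigashi, R. Longo, Classification of local conformal nets. Case $c<1$, \emph{Ann. of Math.} 160 (2004).
\bibitem{KL06} Y. Kawahigashi, R. Longo, Local conformal nets arising from framed vertex operator algebras, \emph{Adv. Math.} 206 (2006).
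\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, Multi-interval subfactors and modularity of representations in conformal field theory, \emph{Commun. Math. Phys.} 219 (2001).
\bibitem{Kec} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{LR} R. Longo, K.-H. Rehren, Nets of subfactors, \emph{Rev. Math. Phys.} 7 (1995).
\bibitem{LT} R. Longo, Y. Tanimoto, Rotational KMS states and type I conformal nets, \emph{Commun. Math. Phys.} 357 (2018).
\bibitem{MS} A. Mar\'in-Salvador, The crossed braided tensor category of twisted and untwisted representations of the Heisenberg conformal net, arXiv:2608.02574.
\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner, Conformal covariance and the split property, \emph{Commun. Math. Phys.} 357 (2018).
\bibitem{PZ} V. B. Petkova, J.-B. Zuber, Generalised twisted partition functions, \emph{Phys. Lett. B} 504 (2001).
\bibitem{PP} M. Pimsner, S. Popa, Entropy and index for subfactors, \emph{Ann. Sci. \'Ec. Norm. Sup.} 19 (1986).
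\bibitem{PS} A. Pressley, G. Segal, \emph{Loop groups}, Oxford University Press, 1986.
\bibitem{Reh} K.-H. Rehren, A new view of the Virasoro algebra, \emph{Lett. Math. Phys.} 30 (1994).
\bibitem{SW} N. Seiberg, E. Witten, String theory and noncommutative geometry, \emph{JHEP} (1999).
\bibitem{TW} R. Thorngren, Y. Wang, Fusion category symmetry II: categoriosities at $c=1$ and beyond, \emph{JHEP} (2024).
\bibitem{Tom} J. Tomiyama, On the projection of norm one in $W^*$-algebras III, \emph{T\^ohoku Math. J.} 11 (1959).
\bibitem{Xu00} F. Xu, Jones--Wassermann subfactors for disconnected intervals, \emph{Commun. Contemp. Math.} 2 (2000).
\end{thebibliography}
}

\end{document}
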